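# The worst-case speed of fictitious play and of Frank–Wolfe for monotone variational inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best general bound for fictitious play, due to Robinson (1951) and Shapiro (1958), needs a number of rounds exponential in the number $n$ of actions, even for constant accuracy. We prove that $n^{O(1/\varepsilon)}$ rounds give duality gap $\varepsilon$ in every zero-sum game with bounded payoffs, under any tie-breaking. We also show that $n^{\Omega(1/\sqrt\varepsilon)}$ rounds can be necessary, even without ties. We then determine the worst-case rate of generalized fictitious play, which is the Frank–Wolfe method for monotone variational inequalities. For $L$-Lipschitz operators on arbitrary compact convex sets, the rate after $k$ steps is $\Theta(1/\log k)$. Under $\mu$-strong monotonicity with $0<\mu<L$, it is $\Theta(k^{-(2/\pi)\arcsin(\mu/L)})$.

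## 1. Problems and results

Logarithms are natural, and $c,C$ denote positive absolute constants.

### 1.1 Fictitious play

Let $A\in[-1,1]^{m\times n}$. In round $t\ge1$ the players choose
$$i_t\in\arg\max_i U_{t-1}(i),\qquad j_t\in\arg\min_j V_{t-1}(j),$$
where $U_t(i)=\sum_{r\le t}A(i,j_r)$ and $V_t(j)=\sum_{r\le t}A(i_r,j)$. The duality gap of the empirical strategies is
$$\mathrm{Gap}_t=(\max U_t-\min V_t)/t\ge0 .$$

**Previous results.** Robinson [1] proved convergence, and Shapiro [2] obtained $\mathrm{Gap}_t=O(t^{-1/(m+n-2)})$. This is still the general upper bound quoted in [5]. It gives no useful guarantee until $t$ is exponential in $m+n$.

Daskalakis and Pan [3] exhibited the rate $\Theta(t^{-1/n})$ using adversarial tie-breaking. Wang [4] obtained $\Theta(t^{-1/3})$ without ties. Abernethy, Lazarsfeld and Wibisono [5] extended this to $\Theta(t^{-1/k})$ with $(k+1)^2-5$ actions. These lower bounds fix the game and have game-dependent constants. They leave open whether a fixed accuracy requires exponentially many rounds.

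**Theorem 1.** For every $A\in[-1,1]^{m\times n}$, every tie-breaking rule and every $T\ge2$,
$$\mathrm{Gap}_T\le\frac{6+2\log(mn)}{\log T}.$$

**Theorem 2.** For all odd $K,B\ge3$ there is a skew-symmetric game with entries in $[-1,1]$ and at most $CK^3B^5$ actions with the following property. After a prescribed common first action, best responses are unique and $\mathrm{Gap}_t>1/(4K^2)$ at every time $1\le t\le B^K$.

Take $K\asymp\varepsilon^{-1/2}$ and $B\asymp n^{1/10}$. For $\varepsilon\le1/36$ and $n\ge C\varepsilon^{-3}$, the worst-case number of rounds needed for gap $\varepsilon$, with at most $n$ actions per player, therefore lies between
$$n^{c/\sqrt\varepsilon}\qquad\text{and}\qquad n^{C/\varepsilon}.$$
So fictitious play is a polynomial-time approximation scheme, but not a fully polynomial one.

### 1.2 Monotone variational inequalities

Let $X\subset\mathbb R^d$ be compact and convex, with Euclidean diameter at most $D$. Let $F:X\to\mathbb R^d$ be $L$-Lipschitz and satisfy
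$$\langle F(x)-F(y),x-y\rangle\ge\mu\|x-y\|^2,\qquad 0\le\mu<L.$$
The gap $G(x)=\max_{y\in X}\langle F(x),x-y\rangle$ vanishes exactly at solutions of the variational inequality. Starting from $x_0\in X$, the Frank–Wolfe iteration is
$$v_k\in\arg\min_{v\in X}\langle F(x_k),v\rangle,\qquad x_{k+1}=x_k+\gamma_k(v_k-x_k),\qquad \gamma_k\in(0,1].$$
The choice $\gamma_k=1/(k+1)$ is Hammond's generalized fictitious play [6].

**Previous results.** Hammond conjectured convergence for strongly monotone operators on polytopes. Gidel, Jebara and Lacoste-Julien [7] obtained rates for certain saddle-point problems under additional geometric conditions. Hough [8] proved the conjecture, showing $G(x_k)\to0$ for all monotone $C^1$ operators. He gave rates on strongly convex sets and left the rate on general sets open.

Harks [9] proved an $O(1/k)$ rate on polytopes under a coercivity condition on the Jacobian. His constant depends on the instance, and he notes that the bound is not uniform over the class.

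We determine the uniform rate. Define
$$\alpha=\frac2\pi\arcsin\frac\mu L\in[0,1),\qquad \rho(u)=\int_1^u s^{\alpha-1}\,ds=\begin{cases}\log u,&\alpha=0,\\ (u^\alpha-1)/\alpha,&\alpha>0.\end{cases}$$

**Theorem 3.** (a) If $u\ge2$ and $\gamma_i\le1/u$ for $j\le i<k$, then
$$G(x_k)\le G(x_j)\prod_{i=j}^{k-1}(1-\gamma_i)+\frac{102\,LD^2}{(1-\alpha)\rho(u)}.$$
(b) For the steps $\gamma_k=1/(k+1)$ or $\gamma_k=2/(k+2)$, and all $k\ge2$,
$$G(x_k)\le\frac{C\,LD^2}{(1-\alpha)^2\rho(k)}.$$

**Theorem 4.** Fix $L,\mu,D$, an integer $k\ge2$, and any steps $\gamma_0,\dots,\gamma_{k-1}\in(0,1]$. There are a simplex $X\subset\mathbb R^{k+2}$, an affine $F$ satisfying the assumptions, and a starting point such that all oracle answers are unique and
$$G(x_k)\ge\frac{(1-\alpha)LD^2}{40\,\rho(k)}.$$

The two bounds match up to constants whenever $\mu/L$ is bounded away from $1$. In particular, no step-size schedule improves the order. Theorem 4 is consistent with [9] because its instance depends on $k$.

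### 1.3 The idea

Giang-Tran, Ho-Nguyen and Lee [10] analyze conditional gradient steps for bilevel optimization, where the objective $g+\sigma_t f$ changes at every step. They sum by parts against the decreasing sequence $\sigma_t=(t+1)^{-p}$. The resulting drift terms have nonnegative weights, proportional to $\sigma_{t-1}-\sigma_t$, and they combine into a weighted average of past iterates. Their outer-level rate is proved for this average.

In our problems the linear objective also changes at every step, and our proofs contain a similar summation by parts, with the weights indexed by the *age* of an iterate. Our potential is a $\sigma$-weighted sum over the past. Summation by parts produces nonnegative multiples of the amounts by which the current best response was suboptimal earlier, and these terms have a favorable sign. Games call for the endpoint $p=1$. Variational inequalities call for a truncated version of $p=1-\alpha$.

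Several ideas are borrowed:

- Comparing the last iterate with its predecessors at all lags is familiar from Shamir and Zhang [11].
- Section 2 uses the classical estimate of a Marcinkiewicz-type sum by the Hardy–Littlewood maximal function.
- Lemma 7 is a frequency-domain multiplier argument in the spirit of Zames and Falb [12].
- Removing ties through the first action follows Wang [4].

## 2. Proof of Theorem 1

Put $\Psi_t=\max U_t-\min V_t$, with $\Psi_t=0$ for $t\le0$. Define the slacks
$$a_t(i)=\max U_t-U_t(i)\ge0,\qquad b_t(j)=V_t(j)-\min V_t\ge0.$$
Each of $\Psi_t,a_t(i),b_t(j)$ changes by at most $2$ per round. Also $a_{r-1}(i_r)=b_{r-1}(j_r)=0$.

**A window inequality.** For $0\le s<t$,
$$\sum_{r=s+1}^t(U_t-U_s)(i_r)=\sum_{r=s+1}^t(V_t-V_s)(j_r),$$
because both sides equal $\sum_{s<r,r'\le t}A(i_r,j_{r'})$. Rewrite this identity in terms of slacks, and drop the nonnegative slacks at time $s$. This gives
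$$\Psi_t-\Psi_s\le\frac1{t-s}\sum_{r=s+1}^t\bigl(a_t(i_r)+b_t(j_r)\bigr).\tag{1}$$

**The potential.** Let $\sigma_h=1/(h+1)$ and $W_t=\sum_{h\ge0}\sigma_h\Psi_{t-h}$. Summation by parts gives
$$W_t-W_{t-1}=\sum_{h\ge1}(\sigma_{h-1}-\sigma_h)(\Psi_t-\Psi_{t-h}).\tag{2}$$
Let $M_t(i)$ be the largest relative frequency of row $i$ in a window $(s,t]$ with $0\le s<t$. Define $M'_t(j)$ likewise for columns.

Apply (1) to each term of (2), with $s=\max(t-h,0)$. Suppose row $i$ was last played in round $t-d+1$. Then $a_t(i)\le2d$, and $i$ occurs in the window only when $h\ge d$. Its total contribution is thus at most
$$2d\,M_t(i)\sum_{h\ge d}(\sigma_{h-1}-\sigma_h)=2M_t(i).$$
Rows not yet played contribute nothing. The same holds for columns, so
$$W_t-W_{t-1}\le2\sum_iM_t(i)+2\sum_jM'_t(j).\tag{3}$$

**The maximal inequality.** Suppose row $i$ is played $N_i>0$ times up to round $T$, and let $\lambda>0$. Take the largest $t\le T$ with $M_t(i)>\lambda$, select a window $(s,t]$ witnessing this, and repeat among times at most $s$. The selected windows are disjoint and cover every $t\le T$ with $M_t(i)>\lambda$. Their total length is at most $N_i/\lambda$. Hence
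$$\sum_{t=1}^TM_t(i)\le\int_0^1\min(T,N_i/\lambda)\,d\lambda=N_i\Bigl(1+\log\frac T{N_i}\Bigr).$$
A distribution on $m$ points has entropy at most $\log m$, so the sum over rows is at most $T(1+\log m)$. The same argument applies to columns. Summing (3), with $W_0=0$, gives $W_T\le T(4+2\log(mn))$.

On the other hand,
$$W_T\ge\sum_{h=0}^{T-1}\frac{\Psi_T-2h}{h+1}\ge\Psi_T\log T-2T.$$
The two bounds prove the theorem. ∎

## 3. Proof of Theorem 2

In a skew-symmetric game with common actions, $V_t=-U_t$. Both players then have the same best responses, and $\mathrm{Gap}_t=2\max U_t/t$. We make the players run a $K$-digit counter in base $B$ while $\max U_t$ grows at the constant rate
$$\eta=\frac{1-1/B}{K^2}\ge\frac2{3K^2}.$$

### 3.1 The counter

Write $[\cdot]$ for an indicator and put $P=KB^2$. For odd $M$, let $s_M(x)$ equal $0$ if $x\equiv0$, equal $1$ if $x\equiv1,\dots,(M-1)/2$, and equal $-1$ otherwise, all modulo $M$. This function is odd.

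For $0\le a<B^2$ put $\mathrm{lo}(a)=a\bmod B$ and $\mathrm{hi}(a)=\lfloor a/B\rfloor$. For $t\in\mathbb Z$ put
$$\ell_j(t)=\lfloor t/B^j\rfloor\bmod B^2.$$
Then $\mathrm{hi}(\ell_j(t))=\mathrm{lo}(\ell_{j+1}(t))$.

An action is a pair $w=(p,a)$ with $0\le p<P$ and $0\le a<B^2$. Its *level* is $p\bmod K$. For $w=(p,a)$ of level $j$ and $w'=(q,b)$ of level $l$, define
$$A_0(w,w')=3s_P(p-q)+R(w,w'),$$
where
$$\begin{aligned}R(w,w')={}&2s_{B^2}(a-b)\,[l=j]\\&+\bigl([\mathrm{lo}(a)=\mathrm{hi}(b)]-\tfrac1B\bigr)[l=j-1]\\&-\bigl([\mathrm{hi}(a)=\mathrm{lo}(b)]-\tfrac1B\bigr)[l=j+1]\\&+K\eta\bigl([l=K-1]-[j=K-1]\bigr).\end{aligned}$$
Both matrices are skew-symmetric, with $|R|\le2$ and $|A_0|\le5$.

For an integer $u=Kt+j$ with $0\le j<K$, the *scheduled action* is
$$w_u=(u\bmod P,\ \ell_j(t)).$$
We call $t$ the *block* of $u$. Define $Y_w$ on $\mathbb Z$ by
$$Y_w(0)=0,\qquad Y_w(u+1)-Y_w(u)=A_0(w,w_u)-\eta.$$
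Let $N=KB^K$. For $w\in\{w_0,\dots,w_{N-1}\}$, let $o_w$ be the value of $Y_w$ at the first $u\ge0$ with $w_u=w$.

**Lemma 5.** For such $w$ and $0\le u<N$, we have $Y_w(u)\le o_w$, with equality exactly when $w_u=w$. In particular, $o_w\ge0$.

*Proof.* Let $w=(p,a)$ have level $j$. Call $u$ a *turn* if $u\equiv p\pmod P$. Since $|R-\eta|<3$, after a turn $u$ the sequence $Y_w(u+1),\dots,Y_w(u+P)$ first strictly decreases and then strictly increases. It therefore suffices to find a number $o$ such that every turn $u\in(-P,N+P)$ satisfies
$$Y_w(u)\le o\ \text{ with equality iff }w_u=w,\qquad Y_w(u+1)<o.\tag{4}$$
Define $\hat Y$ like $Y_w$, with $R$ in place of $A_0$. The difference $Y_w-\hat Y$ has one common value at all turns and their immediate successors. So it suffices to prove (4) for $\hat Y$.

*Level $j=0$.* Over $P$ consecutive steps, $\ell_0$ takes each value once and $\mathrm{lo}(\ell_1)$ takes each value $B$ times. The first three terms of $R$ thus sum to zero, and the last sums to $P\eta$. Hence $\hat Y$ is $P$-periodic. At every turn, $w_u=w$ and $\hat Y(u+1)=\hat Y(u)-\eta$. This proves (4).

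*Level $j\ge1$.* Put $e(t)=[\mathrm{lo}(a)=\mathrm{lo}(\ell_j(t))]$. Put $h(t)=[\mathrm{hi}(a)=\mathrm{hi}(\ell_j(t))]$ if $j<K-1$, and $h(t)=1$ if $j=K-1$.

The $K$ steps starting at $Kt+j$ meet level $j$ in block $t$, level $j+1$ (if it exists) in block $t$, and level $j-1$ in block $t+1$. They change $\hat Y$ by
$$2s_{B^2}(a-\ell_j(t))-h(t)+e(t+1).$$
Thus $Z(t)=\hat Y(Kt+j)-e(t)$ satisfies
$$Z(t+1)-Z(t)=2s_{B^2}(a-\ell_j(t))+e(t)-h(t).\tag{5}$$
This increment is zero when $\ell_j(t)=a$. Otherwise it has the sign of $s_{B^2}(a-\ell_j(t))$.

If $j<K-1$, the increments sum to zero over a period of $\ell_j$. So $Z$ is periodic: it rises before each run with $\ell_j=a$, is constant along the run, and then falls.

If $j=K-1$, only $-B^2\le t<B^K+B^2$ matters. There $\lfloor t/B^{K-1}\rfloor\in[-1,B]$, while $0\le a<B$. These differ by at most $B\le(B^2-1)/2$. So $Z$ rises, is constant, and falls, just once.

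In both cases, let $Z^*$ be the maximum of $Z$ on the relevant range. Then $Z(t)=Z^*$ whenever $\ell_j(t)=a$. At any other maximizer, $\ell_j(t)\equiv a+1$, so $e(t)=0$. Therefore $\hat Y(Kt+j)\le Z^*+1$, with equality exactly when $\ell_j(t)=a$. Finally, (5) gives
$$\hat Y(Kt+j+1)=Z(t+1)+h(t)-\eta<Z^*+1.$$
This proves (4). ∎

**Lemma 6.** For $1\le u\le N$,
$$\sum_{r=0}^{u-1}o_{w_r}\le\eta u\,(15PK^2+84u).$$

*Proof.* Partial sums of the term $3s_P$ are at most $3P$. The positive contributions of $R$ total at most $4$ per block. So an action appearing within the first $t$ blocks has $o_w\le3P+4t$.

Let $\tau=\lceil u/K\rceil$, and consider a level-$j$ action appearing in the first $\tau$ blocks. If $B^j\ge\tau$, its second coordinate is $0$, and it appears within the first $B^2$ blocks. Otherwise, by periodicity, it appears within the first $\min(\tau,B^{j+2})$ blocks. Separating the two largest indices from a geometric sum gives
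$$\sum_{j:\,B^j<\tau}\min(\tau,B^{j+2})\le2\tau+\tfrac32\tau.$$
Each block therefore contributes at most $K(3P+4B^2)+14\tau\le5KP+14\tau$.

If $u\ge K$, then $\tau\le2u/K$, and the total is at most $u(10P+56u/K^2)$. If $u<K$, the same bound holds because each term is at most $3P+4$. Now use $1\le\frac32K^2\eta$. ∎

### 3.2 Starting from zero scores

By Lemma 5, fictitious play follows the schedule if each action $w$ starts with score $-o_w$. We create these offsets by running the counter in stages of increasing length.

Stage $0$ consists of one action $z$, played in round $1$. Put $T_0=1$. Stage $k\ge1$ has length
$$N_k=\begin{cases}1,&T_{k-1}<30PK^2,\\ \lfloor T_{k-1}/200\rfloor,&\text{otherwise},\end{cases}$$
and ends at $T_k=T_{k-1}+N_k$. Stop at the first $k$ with $T_k>B^K$. Every stage then has $N_k\le B^K<N$.

Stage $k$ uses fresh copies of the distinct actions among $w_0,\dots,w_{N_k-1}$, with mutual payoffs $A_0$. It is intended to play this sequence. Lemma 6 and $o_{w_0}=0$ give
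$$\sum_{r=0}^{u-1}o_{w_r}\le\eta u\,T_{k-1}\qquad(1\le u\le N_k).\tag{6}$$
For $w$ in stage $k$ and $w'$ in an earlier stage, set
$$A(w,w')=-A(w',w)=\eta+\frac{\eta/2-o_w}{T_{k-1}}-\frac\eta2[w'=z].$$
These entries have absolute value below $1$. Indeed, either $o_w=0$ or $o_w\le5N_k\le T_{k-1}/40$.

Along the intended play, let $E_t(w)=U_t(w)-\eta t$. We follow an action $w$ of stage $k\ge1$.

- **Before its stage.** For $1\le t\le T_{k-1}$,
$$E_t(w)=-\frac\eta2\Bigl(1-\frac t{T_{k-1}}\Bigr)-\frac{t\,o_w}{T_{k-1}}.$$
This is negative for $t<T_{k-1}$ and equals $-o_w$ at $t=T_{k-1}$.
- **During its stage.** For $0\le u\le N_k$, we have $E_{T_{k-1}+u}(w)=Y_w(u)-o_w\le0$, with equality exactly when $w=w_u$.
- **After its stage.** A play of $w_r$ in a later stage $k'$ changes $E(w)$ by less than $-\eta+o_{w_r}/T_{k'-1}$. By (6), $E(w)$ is negative after every such play.

The last point also applies to $z$, which starts with $E_1(z)=-\eta$.

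So at every time $1\le t\le B^K$, the intended next action is a best response and has score $\eta t$. Any other best response belongs to the preceding stage and is not $z$.

To remove these ties, add $k\xi$ to $A(w,z)$ for each $w$ in stage $k\ge1$, and subtract it from $A(z,w)$. For small $\xi>0$, the finitely many strict comparisons persist, and every tie is resolved in favor of the intended action. We still have $\max U_t\ge\eta t$.

The matrix $A/5$ has entries in $[-1,1]$ and gap at least $2\eta/5>1/(4K^2)$. There are at most $30PK^2$ stages of length one. Every other stage multiplies the elapsed time by at least $1+1/400$. There are thus $O(K\log B)$ of them, each with at most $PB^2$ actions. The total number of actions is $O(K^3B^5)$. ∎

## 4. Proof of Theorem 3

Put $\beta=(1-\alpha)/2\in(0,\frac12]$. For $a\ge2$ and $b\ge1$,
$$\rho(b)\le2(b^{1-\beta}-1),\qquad \rho(ab)\le4b^{1-\beta}\rho(a).\tag{7}$$
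The first bound follows from $s^{\alpha-1}\le s^{-\beta}$ for $s\ge1$. For the second, use $\rho(ab)=\rho(a)+a^\alpha\rho(b)$ and $\rho(a)\ge\int_{a/2}^as^{\alpha-1}ds\ge a^\alpha/2$.

Optimality of $v_i$ gives, for all $x,y\in X$,
$$\langle F(x),v_i-y\rangle\le\langle F(x)-F(x_i),v_i-y\rangle\le LD\|x-x_i\|.\tag{8}$$

### 4.1 The weights

Fix $2\le\theta<\Lambda$ and put $\bar\rho=\rho(\Lambda/\theta)$. Let $c_\alpha=\sin(\pi\alpha)/(\pi\alpha)$, with $c_0=1$. By the beta integral, $c_\alpha y^\alpha(1+y)^{-2}$ is a probability density on $(0,\infty)$. For $r\ge0$ define
$$\sigma(r)=\frac{\Lambda-\theta}{\bar\rho}\int_0^\infty\frac{c_\alpha y^\alpha}{(1+y)^2}\,e^{-\lambda(y)r}\,dy,\qquad\lambda(y)=\frac{\Lambda+\theta y}{1+y}\in(\theta,\Lambda).$$
Extend $\rho$ to $\mathbb C\setminus(-\infty,0]$ using principal branches. The standard integral formula for powers and logarithms is
$$\rho(\zeta)=c_\alpha\int_0^\infty\frac{y^\alpha(\zeta-1)}{(1+y)(\zeta+y)}\,dy.$$
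For $\zeta=\frac{z+\Lambda}{z+\theta}$ we have $\frac{\zeta-1}{\zeta+y}=\frac{\Lambda-\theta}{(1+y)(z+\lambda(y))}$. Hence
$$\int_0^\infty\sigma(r)e^{-zr}\,dr=\frac1{\bar\rho}\,\rho\Bigl(\frac{z+\Lambda}{z+\theta}\Bigr)\qquad(\operatorname{Re}z>-\theta).\tag{9}$$
Taking $z=0$ shows that $\sigma$ is a probability density. It is a positive mixture of exponentials with rates above $\theta$, so
$$\sigma(0)\le\Lambda/\bar\rho,\qquad-\sigma'-\sigma\ge0,\qquad\int_0^\infty r\sigma(r)\,dr\le1/\theta.\tag{10}$$
Write $(\sigma*h)(\tau)=\int_0^\infty\sigma(r)h(\tau-r)\,dr$.

**Lemma 7.** Let $x:\mathbb R\to X$ be $D$-Lipschitz, and constant on each of $(-\infty,-m]$ and $[0,\infty)$. Put $f=F\circ x$. Then
$$Q:=\int_{-m}^0e^\tau\langle(\sigma*f')(\tau),x'(\tau)\rangle\,d\tau\ge-\frac{\pi LD^2m}{2\bar\rho}.$$

*Proof.* Put $g=f-\mu x$ and $\nu=\sqrt{L^2-\mu^2}$. The assumptions on $F$ imply that increments over any interval satisfy
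$$\langle\Delta g,\Delta x\rangle\ge0,\qquad\|\Delta g\|\le\nu\|\Delta x\|.\tag{11}$$
Let $\varphi$ and $\xi$ be the unitary Fourier transforms of $e^{\tau/2}g'(\tau)$ and $e^{\tau/2}x'(\tau)$. Then $\|\varphi\|_2\le\nu\|\xi\|_2$ and $\|\xi\|_2^2\le mD^2$.

Write $a(\omega)+ib(\omega)$ for the value of (9) at $z=i\omega-\frac12$. We have $a\ge0$, since $\operatorname{Re}\frac1{z+\lambda}>0$ for $\lambda>\theta$. Plancherel's theorem gives
$$Q=\mu\int a\|\xi\|^2+\int a\operatorname{Re}\langle\varphi,\xi\rangle-\int b\operatorname{Im}\langle\varphi,\xi\rangle.\tag{12}$$

*The symmetric part.* In the time domain, the middle term of (12) is the bilinear form
$$\mathcal B(g,x)=\frac12\iint e^{\max(s,t)}\sigma(|t-s|)\langle g'(s),x'(t)\rangle\,ds\,dt.$$
For $\lambda>1$,
$$e^{\max(s,t)-\lambda|t-s|}=\lambda(\lambda-1)\iint_{p<\min(s,t),\ q>\max(s,t)}e^{\lambda p-(\lambda-1)q}\,dp\,dq.$$
By Fubini's theorem, there is thus a positive measure $\Pi$, depending only on $\sigma$, such that
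$$\mathcal B(g,x)=\int\langle g(q)-g(p),x(q)-x(p)\rangle\,d\Pi(p,q).$$
The same formula holds for $\mathcal B(g,g)$ and $\mathcal B(x,x)$. From (11) we conclude that
$$\int a\operatorname{Re}\langle\varphi,\xi\rangle\ge0,\qquad\int a\|\varphi\|^2\le\nu^2\int a\|\xi\|^2.\tag{13}$$

*The skew part.* The numbers $z+\Lambda$ and $z+\theta$ have positive real parts and equal imaginary parts. Their ratio $\zeta$ therefore has $|\arg\zeta|<\pi/2$.

Suppose $\alpha>0$. Then $\zeta^\alpha=1+\alpha\bar\rho(a+ib)$ has argument at most $\pi\alpha/2$ in absolute value. Hence
$$|b|\le\tan(\pi\alpha/2)\Bigl(a+\frac1{\alpha\bar\rho}\Bigr).$$
The definition of $\alpha$ gives $\nu\tan(\pi\alpha/2)=\mu\le\pi\alpha L/2$. So
$$\nu|b|\le\mu a+\frac{\pi L}{2\bar\rho}.\tag{14}$$
If $\alpha=0$, then $b=(\arg\zeta)/\bar\rho$ and $\nu=L$, so (14) holds again.

By (13), (14) and Cauchy–Schwarz,
$$\int|b|\,\|\varphi\|\,\|\xi\|\le\mu\int a\|\xi\|^2+\frac{\pi L}{2\bar\rho}\|\xi\|_2^2.$$
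Substituting this and (13) into (12) proves the lemma. ∎

### 4.2 An inequality for the weighted average

Assume the hypotheses of part (a). Interpolate $x_j,\dots,x_k$ by giving step $i$ the duration $-\log(1-\gamma_i)$. During that step, let $v(\tau)=v_i$ and $x'=v-x$. The path is $D$-Lipschitz and runs along the segment from $x_i$ to $x_{i+1}$. Write $G_\tau=G(x(\tau))$.

Fix a piece of this path of duration $m_0\le1$, and shift time so that it occupies $[-m_0,0]$. For $0\le m\le m_0$ define
$$\delta(m)=G_0-e^{-m}G_{-m}.$$
Solving the differential equation gives
$$x(0)=e^{-m}x(-m)+(1-e^{-m})\bar v,\tag{15}$$
where $\bar v$ is a convex combination of oracle answers. For $y\in X$, (8) gives $\langle F(x(0)),\bar v-y\rangle\le LD^2$. Lipschitz continuity gives $\langle F(x(0)),x(-m)-y\rangle\le G_{-m}+mLD^2$. Therefore
$$\delta(m)\le2mLD^2.\tag{16}$$

**Lemma 8.** For $0<m\le m_0$,
$$\delta(m)\le\int_0^\infty\sigma(r)\,\delta(\min(r,m))\,dr+\frac{mLD^2}{\bar\rho}\Bigl(\frac\Lambda u+\frac\pi2\Bigr).$$

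*Proof.* Freeze the path outside $[-m,0]$, as in Lemma 7. Put $f=F\circ x$ and $H(s)=\max_{y\in X}\langle f(s),-y\rangle$. Our potential is
$$W(\tau)=(\sigma*H)(\tau)+\langle(\sigma*f)(\tau),x(\tau)\rangle=\int_0^\infty\sigma(r)\max_{y\in X}\langle f(\tau-r),x(\tau)-y\rangle\,dr.$$
For $\tau\in(-m,0)$, the suboptimality at time $s$ of the answer $v(\tau)$ is
$$S(s,\tau)=H(s)+\langle f(s),v(\tau)\rangle\ge0.$$
By (8) and $\gamma_i\le1/u$, we have $S(\tau,\tau)\le LD^2/u$.

For any bounded Lipschitz $h$, integration by parts gives
$$(\sigma*h)'+\sigma*h=\sigma(0)h-(-\sigma'-\sigma)*h.$$
Apply this to $H$ and $f$, and use $x=v-x'$. For almost every $\tau\in(-m,0)$,
$$W'+W=\sigma(0)S(\tau,\tau)-\int_0^\infty(-\sigma'-\sigma)(r)\,S(\tau-r,\tau)\,dr-\langle\sigma*f',x'\rangle.$$
The integral is nonnegative by (10), so we may discard it. Multiply by $e^\tau$, integrate over $[-m,0]$, and apply Lemma 7. Since $W(-m)=G_{-m}$, this gives
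$$W(0)-e^{-m}G_{-m}\le\frac{mLD^2}{\bar\rho}\Bigl(\frac\Lambda u+\frac\pi2\Bigr).\tag{17}$$

For $0\le r\le m$, apply (15) with $r$ in place of $m$. Since $H(-r)+\langle f(-r),\bar v\rangle\ge0$, we obtain
$$H(-r)+\langle f(-r),x(0)\rangle\ge e^{-r}G_{-r}=G_0-\delta(r).$$
For $r>m$, the left side equals its value at $r=m$. Hence
$$W(0)\ge G_0-\int_0^\infty\sigma(r)\,\delta(\min(r,m))\,dr.$$
Together with (17), this proves the lemma. ∎

### 4.3 From the average to the last iterate

Let $\Gamma=\sup_{0<m\le m_0}\max(\delta(m),0)/m^\beta$. It is finite by (16).

If $mu\ge2$, apply Lemma 8 with $\theta=2/m$ and $\Lambda=2u$. Jensen's inequality and (10) bound its integral term by $\Gamma(m/2)^\beta$. By (7),
$$\delta(m)\le\Gamma(m/2)^\beta+\frac{4mLD^2}{\rho(mu)}\le m^\beta\Bigl(2^{-\beta}\Gamma+\frac{16LD^2}{\rho(u)}\Bigr).$$
If $mu<2$, then (16) and (7) give
$$\delta(m)\le\frac{4m^\beta LD^2}{u^{1-\beta}}\le\frac{8m^\beta LD^2}{\rho(u)}.$$
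Thus $\Gamma\le2^{-\beta}\Gamma+16LD^2/\rho(u)$. Since $1-2^{-\beta}\ge\beta/2$,
$$G_0\le e^{-m_0}G_{-m_0}+\frac{64LD^2}{(1-\alpha)\rho(u)}.$$
Cut the whole path, backwards from its end, into pieces of duration $1$ and possibly one shorter piece. The errors sum geometrically, and $64/(1-e^{-1})<102$. This proves part (a).

For part (b), note that $\gamma_0=1$. So $x_2$ is a convex combination of oracle answers, and (8) gives $G(x_2)\le LD^2$.

For $k\ge3$, apply part (a) with $j=\lceil k/2\rceil$ and $u=1+j/2\ge\max(2,k/4)$. The product in (a) is at most $j/k$, and $\rho(k)\le16\rho(u)$ by (7). Hence
$$kG(x_k)\le jG(x_j)+\frac{CLD^2}{1-\alpha}\cdot\frac k{\rho(k)}.$$
Iterate until the index reaches $2$. The successive indices satisfy $2\le k_i\le(2/3)^ik$, so (7) gives
$$\sum_i\frac{k_i}{\rho(k_i)}\le\frac{4k}{\rho(k)}\sum_{i\ge0}(2/3)^{i\beta}\le\frac{Ck}{(1-\alpha)\rho(k)}.$$
The remaining term $2G(x_2)\le2LD^2/\rho(2)$ is covered by the same sum. Dividing by $k$ proves part (b). ∎

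## 5. Proof of Theorem 4

Choose $a\in(0,1)$ with $a\ge\alpha$, and put $\mu'=L\sin(\pi a/2)\ge\mu$. Expand
$$(1-z)^{a-1}=\sum_{h\ge0}t_hz^h,\qquad t_h=\prod_{i=1}^h(1-a/i).$$
The coefficients are positive and decreasing. Since $1-a/i\ge(1-1/i)^a$, we have $t_k\ge(1-a)k^{-a}$.

**The operator.** Let $M$ be the upper triangular matrix with $M_{ij}=t_{j-i}$ for $0\le i\le j\le k+1$. For a complex vector $w$,
$$w^*Mw=\lim_{r\uparrow1}\frac1{2\pi}\int_0^{2\pi}(1-re^{\mathrm i\vartheta})^{a-1}\Bigl|\sum_jw_je^{-\mathrm ij\vartheta}\Bigr|^2d\vartheta.$$
The first factor in the integrand has modulus at least $2^{a-1}$. Its argument is at most $\phi=(1-a)\pi/2$ in absolute value. Consequently $S=(M+M^\top)/2$ is positive definite, and
$$|\operatorname{Im}w^*Mw|\le(\tan\phi)\,w^*Sw.$$
Thus $S^{-1/2}MS^{-1/2}=I+J$, where $J$ is skew-symmetric and $\|J\|\le\tan\phi$. The linear map $F_0=\mu'(I+J)$ is $\mu'$-strongly monotone and has norm at most $\mu'/\cos\phi=L$.

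**The domain.** Put $p_i=(D/\sqrt2)S^{1/2}e_i$ and $X=\operatorname{conv}\{0,p_0,\dots,p_{k+1}\}$. The matrix $S$ has unit diagonal and nonnegative entries, so $X$ has diameter at most $D$. Moreover,
$$\langle F_0(p_j),p_i\rangle=\tfrac12\mu'D^2M_{ij}.\tag{18}$$

**The trajectory.** Consider the sequence with $x_0=p_0$ and $v_s=p_{s+1}$. Each $x_s$ is a convex combination of $p_0,\dots,p_s$ with positive weight on $p_s$. By (18), $\langle F_0(x_s),p_i\rangle$ is positive for $i\le s$ and zero for $i>s$.

Choose $b$ with $\langle b,p_i\rangle=-1/(i+1)$ for all $i$, and let $F=F_0+\xi b$. For small $\xi>0$, the point $p_{s+1}$ is the unique oracle answer at $x_s$ for every $s\le k$. So this sequence is the Frank–Wolfe trajectory of $F$.

Write $x_k=\sum_{j\le k}\lambda_jp_j$. Since $0\in X$, we have $G(x_k)\ge\langle F_0(x_k),x_k\rangle-\xi$. Also $\sum_{i\le j}\lambda_i\lambda_j\ge\frac12$ and $\mu'\ge aL$, so
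$$\langle F_0(x_k),x_k\rangle=\frac{\mu'D^2}2\sum_{i\le j}t_{j-i}\lambda_i\lambda_j\ge\frac{\mu'D^2t_k}4\ge\frac{LD^2}4\,a(1-a)k^{-a}.\tag{19}$$

**The choice of $a$.**

- If $\alpha\ge1/(3\log k)$, take $a=\alpha$. Then $\rho(k)\ge k^\alpha/(4\alpha)$, so (19) is at least $(1-\alpha)LD^2/(16\rho(k))$.
- Otherwise take $a=1/(3\log k)<1/2$. Then (19) is at least $LD^2/(34\log k)\ge LD^2/(34\rho(k))$.

Taking $\xi$ small enough completes the proof. ∎

## 6. What remains open

For variational inequalities, the order of the worst-case rate is determined for every fixed $\mu/L\in[0,1)$. Our constants deteriorate as $\mu/L\to1$.

For matrix games, we have not found the exact power of $1/\varepsilon$ in the exponent of $n$. It lies between $1/2$ and $1$. For one fixed game and $t\to\infty$, Shapiro's bound is eventually stronger than Theorem 1, and we do not address the fixed-game questions raised in [5].
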